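\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$\medskip}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\PP{{\bf P}}
\def\x{{\bf x}}
\def\m{\mathfrak{m}}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\1{{\bf 1}}
\def\LL{{\mathcal L}}
\def\PM{{\mathcal P}_1}
\def\V{{\mathcal V}}
\def\EE{{\mathcal E}}
\def\G{{\mathcal G}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\centerline{\LARGE \bf L\'evy bridges and the equilibria}
\vskip 2mm
\centerline{\LARGE \bf of split-and-merge dynamics}
\vskip 12mm

\noindent{\bf Summary.} Let masses merge as in the multiplicative coalescent, and split in two at the rates which are in detailed balance with a smooth L\'evy density of index $\alpha\in[0,2[$. We prove that every tempered stationary law is reversible, and is a mixture of laws of the jumps of L\'evy bridges. For $\alpha<1$ temperedness is automatic, and the process converges to a Poisson-Kingman law from every partition of the unit mass. For $\alpha\geq1$ the total mass and the jump rates are infinite. The result then characterizes the jumps of stable bridges, and also Aldous' law for the components of the critical random graph.
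\vskip 5mm
\noindent{\bf A.M.S. Classification.} 60 J 25, 60 G 51, 60 G 55, 05 C 80
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
Let $\rho$ be a positive function on $]0,\infty[$ which is of order $x^{-1-\alpha}$ near $0$, with $0\leq\alpha<2$. Rank the atoms of a Poisson measure with intensity $\rho(x)\d x$ and condition their sum, compensated if $\alpha\geq1$, to be equal to $\lambda$. The resulting law $\Pi_\lambda$ is that of the jumps of a L\'evy bridge. For $\rho(x)=\theta x^{-1}\e^{-x}$, $\Pi_1$ is the Poisson-Dirichlet law ${\rm PD}(0,\theta)$. For $\alpha<1$ one obtains the Poisson-Kingman laws \cite{PK}, and the two-parameter laws ${\rm PD}(\alpha,\theta)$ are mixtures of these. The index $\alpha=3/2$ appears at the phase transition of random forests \cite{MY,CC} and of random graphs \cite{Al,JS}.

There is a natural dynamics attached to $\rho$. Any two masses $x$ and $y$ merge at rate $xy$, and a mass $z$ splits into $x$ and $z-x$ at rate $\frac12F(x,z-x)\d x$, where
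\begin{equation}\label{F}
F(x,y)=xy\,\frac{\rho(x)\rho(y)}{\rho(x+y)}\,.
\end{equation}
This is the detailed balance relation of Kelly \cite{Ke} and Whittle \cite{Wh}. For partitions of an integer, detailed balance and irreducibility identify the equilibrium at once; see Durrett {\it et al.} \cite{DGG}. With infinitely many masses irreducibility is lost, and one has to decide whether there are other equilibria.

For $\rho(x)=\theta x^{-1}\e^{-x}$ the dynamics is the uniform split-and-merge process, studied in \cite{Ts,GK,MZZ,Pi}. Vershik conjectured that ${\rm PD}(0,1)$ is its only invariant law when $\theta=1$. This was proved by Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ} using the characters of the symmetric group, and again by Schramm \cite{Sch} using a coupling. Goldschmidt {\it et al.} \cite{GUW} point out that the coupling extends to $\theta\leq1$. For $0<\alpha<1$, Bertoin \cite{Be} showed that ${\rm PD}(\alpha,\theta)$ is the unique reversible law of a process of a different kind, in which every event involves infinitely many masses. Uniqueness there comes from the fact that a finite sample evolves as a Markov chain, which is false for split-and-merge dynamics.

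Our aim is to establish the analogue of Vershik's conjecture in the whole range $0\leq\alpha<2$. We are mainly concerned with the case $\alpha\geq1$. The masses are then only square-summable, each of them splits and merges infinitely often in any time interval, and small masses interact mostly with one another. For instance, $\rho(x)=cx^{-5/2}$ yields the superposition of Aldous' multiplicative coalescent \cite{Al} and of the Aldous-Pitman fragmentation \cite{AP}. Theorem \ref{T1} states that {\it the tempered equilibria are mixtures of the laws $\Pi_\lambda$}. Here tempered means, roughly, that the number of masses larger than $\eps$ is $\int_\eps^1\rho+O(\eps^{-\beta})$ for some $\beta<1$. This is the range of exponents which ensures that the compensated sum converges. No absolute continuity or smoothness of the law is assumed.

For $\alpha<1$ we prove that every equilibrium on the partitions of the unit mass is tempered, and we obtain convergence from every initial state (Theorem \ref{T2}). For a suitable $\rho$ of index $3/2$, we get a characterization of the component sizes of the critical random graph (Corollary \ref{C1}). The dynamics used there acts on masses alone, unlike the dynamical percolation of Rossignol \cite{Ro}, which acts on metric spaces.

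The proof combines two classical ideas. As in \cite{Be}, we observe the masses through a sample from Kingman's paint-box. We then test stationarity against the logarithm of the density of the sample. This is in the spirit of the free energy method of Holley and Stroock \cite{HS}, and of the mollification used by Bogachev and R\"ockner \cite{BR} for diffusions. Since the sample is not Markovian, error terms appear, and for $\alpha\geq1$ they are summed against a divergent total rate. The main point of this work is that they can be absorbed by the entropy production itself as soon as $\alpha<2$.

\section{Some preliminaries}
In this section we define the generator and its equilibria. We then construct the bridge laws and show that they are characterized by reversibility. The letter $C$ denotes a finite constant which may change from line to line.

\subsection{Rates and equilibria}
Throughout, $\alpha\in[0,2[$ and $\rho:]0,\infty[\to]0,\infty[$ is a smooth function such that
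\begin{align}
&C^{-1}\leq x^{1+\alpha}\rho(x)\leq C &&\hbox{for }0<x\leq1,\tag{A1}\\
&|(x\partial_x)^r\log\rho(x)|\leq C_r(1+x)^{C_r}&&\hbox{for }x>0,\ r\geq1,\tag{A2}\\
&F(x,y)\leq Cx^{-\alpha}y(1+y)^C&&\hbox{for }0<x\leq y.\tag{A3}
\end{align}
These conditions hold in the gamma case $\rho(x)=\theta x^{-1}\e^{-x}$, where $F(x,y)=\theta(x+y)$. They hold in the stable case $\rho(x)=cx^{-1-\alpha}$, where $z$ splits into $sz$ and $(1-s)z$ at rate $\frac c2z^{2-\alpha}(s(1-s))^{-\alpha}\d s$. A third example is
\begin{equation}\label{ER}
\rho(x)=(2\pi)^{-1/2}x^{-5/2}\Psi(x^{3/2}),
\end{equation}
where $\Psi$ is the moment generating function of the area under a normalized Brownian excursion. One has $\Psi(t)\sim\frac12t^2\e^{t^2/24}$ as $t\to\infty$; see Section 3 of \cite{JS}. Condition (A2) then follows from $\Psi^{(r)}(t)\leq r!\,\delta^{-r}\Psi(t+\delta)$ with $\delta=1/(1+t)$, and (A3) from $\Psi(s)\Psi(t)\leq\Psi(s+t)$.

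A {\it configuration} is a sequence $\x=(x_1\geq x_2\geq\cdots\geq0)$ with $\sum x_i^2<\infty$. We identify it with the family of its positive terms. We write $\x\oplus y$ for $\x$ with a term $y$ added, and $\x^i$, $\x^{i,i'}$ for $\x$ with the indicated terms removed. The generator is
\begin{align*}
\LL f(\x)={}&\frac12\sum_{i\neq i'}x_ix_{i'}\left(f(\x^{i,i'}\oplus(x_i+x_{i'}))-f(\x)\right)\\
&+\frac12\sum_i\int_0^{x_i}F(y,x_i-y)\left(f(\x^i\oplus y\oplus(x_i-y))-f(\x)\right)\d y .
\end{align*}
Our test functions are $f_\varphi(\x)=\prod_i(1-\varphi(x_i))$, where $\varphi$ is of class $C^2$, takes values in $[0,1]$ and has compact support in $]0,\infty[$. They span an algebra and determine finite measures. Taylor's formula and (A3) give
\begin{equation}\label{dom}
\begin{gathered}
|f_\varphi(\x\oplus x\oplus y)-f_\varphi(\x\oplus(x+y))|\leq(\|\varphi''\|_\infty+\|\varphi'\|_\infty^2)\,xy,\\
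\int_0^zy(z-y)F(y,z-y)\d y\leq Cz^2(1+z)^C .
\end{gathered}
\end{equation}
So the series $\LL f_\varphi(\x)$ converges absolutely and is bounded by a polynomial in $\sum x_i^2$.

Let $\mu$ be the law of a random configuration $\x$. We call $\mu$ an {\it equilibrium} if $\E\,\LL f_\varphi(\x)=0$ for every test function. When $\sum x_i^2$ has moments of all orders, this holds for the marginal law of any stationary solution of the martingale problem for $\LL$. We call $\mu$ {\it reversible} if for every measurable $G\geq0$,
\begin{equation}\label{rev}
\E\sum_{i\neq i'}x_ix_{i'}G(x_i,x_{i'},\x^{i,i'})=\E\sum_i\int_0^{x_i}F(y,x_i-y)G(y,x_i-y,\x^i)\d y .
\end{equation}
Finally, set $N(\eps)={\rm Card}\{i:x_i>\eps\}$ and $\bar\rho(\eps)=\int_{\eps\wedge1}^1\rho(x)\d x$. We call $\mu$ {\it tempered} if there is $\beta<1$ such that for every $p<\infty$,
\begin{equation}\label{temp}
\|x_1\|_p<\infty\quad\hbox{and}\quad\|N(\eps)-\bar\rho(\eps)\|_p\leq C_p\,\eps^{-\beta}\quad\hbox{for }0<\eps\leq1 ,
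\end{equation}
where $\|\cdot\|_p$ is the norm in $L^p(\mu)$. Increasing $\beta$, we always assume that $\beta>\alpha/2$, and that $\beta>\alpha$ if $\alpha<1$. Then $\|N(\eps)\|_p\leq C_p\eps^{-(\alpha\vee\beta)}$. It follows that $\sum x_i^2$ has moments of all orders and that
\begin{equation}\label{loc}
\E\sum_{i:\,x_i\leq K}1/\rho(x_i)<\infty\qquad\hbox{for every }K<\infty .
\end{equation}

The {\it mass} $\m(\x)$ of a configuration is the limit along $\eps=2^{-k}$, when it exists, of
$$\m_\eps(\x)=\sum_ix_i\1_{\{x_i>\eps\}}-\1_{\{\alpha\geq1\}}\int_\eps^1x\rho(x)\d x .$$
It is preserved by splitting and by merging. It is a.s. well defined and finite under a tempered law, since an integration by parts gives $\|\m_\eps-\m_{2\eps}\|_1\leq C\eps^{1-\beta}$.

\subsection{Bridge laws}
Since \eqref{ER} is not integrable at infinity, we use an unnormalized Poisson measure $\PP$. Under $\PP$, a configuration $\xi$ is the union of a Poisson process $\xi^0$ with intensity $\rho$ on $]0,1]$, and of an independent finite family of terms in $]1,\infty[$ with the $\sigma$-finite distribution $\sum_{k\geq0}\frac1{k!}\prod_{i\leq k}\rho(y_i)\d y_i$. The mass $\m(\xi^0)$ exists by martingale convergence, and its law has no atoms. Mecke's formula (see \cite{LP}) reads
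$$\int\PP(\d\xi)\sum_iG(\xi_i,\xi^i)=\int\PP(\d\xi)\int_0^\infty G(y,\xi)\rho(y)\d y .$$
Fix $\lambda\in\R$, with $\lambda>0$ if $\alpha<1$. Write $z=\lambda-\m(\xi)$, and set $\rho=0$ on $]-\infty,0]$. Define
\begin{equation}\label{Pi}
\Pi_\lambda(f)=\frac1{Z(\lambda)}\int\PP(\d\xi)\,\rho(z)\1_{\{z>\xi_1\}}f(\xi\oplus z),
\end{equation}
provided that the normalizing constant $Z(\lambda)$ is finite. This constant is positive, as one sees by conditioning $\xi$ to have no term larger than a small $\eps$. Mecke's formula shows that $\PP=\int Z(\lambda)\Pi_\lambda\,\d\lambda$, so $\Pi_\lambda$ is a version of $\PP$ conditioned on $\m=\lambda$. Singling out the largest term in this way is a familiar device, cf. \cite{AK}. For $\alpha<1$, we let $\Pi_0$ be the point mass at the null sequence.

\begin{lemma}\label{L1}
{\rm (i)} If $Z(\lambda)<\infty$, then $\Pi_\lambda$ is reversible.

\noindent{\rm (ii)} Suppose that $\alpha<1$, or that $\int_1^\infty\rho<\infty$, or that $\rho$ is given by \eqref{ER}. Then $Z(\lambda)<\infty$ and $\Pi_\lambda$ is tempered.
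\end{lemma}

\proof (i) By Mecke's formula,
\begin{equation}\label{sym}
\int\PP(\d\xi)\rho(z)\sum_kG(\xi_k,z,\xi^k)=\int\PP(\d\xi)\int_0^\infty\rho(y)\rho(z-y)G(y,z-y,\xi)\d y .
\end{equation}
The right-hand side is symmetric in the first two arguments of $G$ and does not charge their diagonal. In particular $\rho(z)\PP(\d\xi)$ does not charge $\{z=\xi_1\}$. We deduce that
$$Z(\lambda)\,\Pi_\lambda\Big(\sum_iG(x_i,\x^i)\Big)=\int\PP(\d\xi)\rho(z)G(z,\xi).$$
Indeed the term $i=1$ gives the integral over $\{z>\xi_1\}$, and by symmetry the other terms give the integral over $\{z<\xi_1\}$. This identity and \eqref{sym} yield \eqref{rev}.

(ii) Suppose first that $\int_1^\infty\rho<\infty$. Then $\PP$ is a multiple of a Poisson law, under which the second bound in \eqref{temp} holds for any $\beta>\alpha/2$. Moreover $z\leq\lambda-\m(\xi^0)$, and the positive part of this variable has exponential moments. By the Cauchy-Schwarz inequality, it suffices to check that the weight $\rho(z)\1_{\{z>\xi_1\}}$ is square integrable.

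On $\{z>1\}$ this holds because (A2) and integrability force $\rho$ to grow at most polynomially. On $\{\xi_1<z\leq1\}$ it holds because $1/z$ has moments of all orders. For $\alpha\geq1$, the latter follows from the fact that $\xi_1\leq\eps$ has probability at most $\e^{-\bar\rho(\eps)}$. For $\alpha<1$, it follows from $\lambda\leq z+z^{1-a}\sum_i(\xi^0_i)^a$ with $\alpha<a<1$. The general case $\alpha<1$ reduces to this one, since only the restriction of $\rho$ to $]0,\lambda]$ matters.

For \eqref{ER}, use the Poisson law whose intensity on $]1,\infty[$ is $\rho(x)\e^{-x^3/20}$. On $\{z>1\}$ the weight is now at most $C\exp((\lambda-\m(\xi^0))^3/20)$. Since $\log\E\,\e^{-s\m(\xi^0)}\sim\frac13(2s)^{3/2}$ as $s\to\infty$, we have $\P(\m(\xi^0)<-t)\leq\exp(-(\frac16+o(1))t^3)$. So the weight is again square integrable. \QED

The converse is a variation on Mecke's characterization of Poisson measures and on the theory of canonical Gibbs measures \cite{Ge}.

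\begin{lemma}\label{L2}
Let $\mu$ be a reversible law which satisfies \eqref{loc}, and such that $\m(\x)=\lambda$ and $x_1>0$ a.s. Then $Z(\lambda)<\infty$ and $\mu=\Pi_\lambda$.
\end{lemma}

\proof Define a measure $Q$ on $\{\m<\lambda\}$ by $Q(f)=\E\sum_if(\x^i)/\rho(x_i)$. Apply \eqref{rev} to $G(x,y,\xi)=H(x,\xi)/(xy\rho(y))$. Since $x_i=\lambda-\m(\x^i)$, we get
$$\int Q(\d\xi)\sum_kH(\xi_k,\xi^k)=\int Q(\d\xi)\int_0^\infty H(y,\xi)\1_{\{\m(\xi)+y<\lambda\}}\rho(y)\d y .$$
Iterating this identity so as to remove all the terms larger than $\eps$, we obtain
\begin{equation}\label{DLR}
Q(f)=\int_{\{\xi_1\leq\eps\}}Q(\d\xi)\sum_{k\geq0}\frac1{k!}\int_{]\eps,\infty[^k}(f\1_{\{\m<\lambda\}})(\xi\oplus y_1\oplus\cdots\oplus y_k)\prod_{i\leq k}\rho(y_i)\d y_i .
\end{equation}
Let $\Omega_K=\{\xi_1\leq K,\ \lambda-K\leq\m(\xi)<\lambda\}$. For large $K$, both $Q(\Omega_K)$ and $\PP(\Omega_K)$ are positive and finite; for the former we use \eqref{loc}. Work under $Q(\cdot\mid\Omega_K)$ and condition on the terms not exceeding $\eps$. These determine $\Delta_\eps=\m-\m_\eps$. By \eqref{DLR}, the other terms form a Poisson process with intensity $\rho$ on $]\eps,K]$, conditioned on $\lambda-K\leq\m_\eps+\Delta_\eps<\lambda$.

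Now $\Delta_\eps\to0$ a.s. along $\eps=2^{-k}$, and the law of $\m$ under $\PP$ has no atoms. So if $f$ is a bounded function of the terms larger than a fixed positive number, its conditional expectation converges a.s. to $\PP(f\mid\Omega_K)$. Hence $Q(\cdot\mid\Omega_K)=\PP(\cdot\mid\Omega_K)$ for all large $K$, and $Q$ is a multiple of the restriction of $\PP$ to $\{\m<\lambda\}$.

By the definition of $Q$, the integral of $\rho(z)\1_{\{z>\xi_1\}}f(\xi\oplus z)$ against $Q$ is $\E(f(\x);x_1>x_2)$. Finally $x_1>x_2$ a.s., because $\rho(z)\PP(\d\xi)$ does not charge $\{z=\xi_1\}$. \QED

\section{The tempered equilibria}
Here is our main result.

\begin{theorem}\label{T1}
Let $0\leq\alpha<2$ and assume {\rm (A1)--(A3)}. For a tempered law $\mu$, the following are equivalent:

{\rm (i)} $\mu$ is an equilibrium;

{\rm (ii)} $\mu$ is reversible;

{\rm (iii)} $\mu=\int\Pi_\lambda\,\mu(\m\in\d\lambda)$.

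\noindent In particular, in each of the cases of Lemma \ref{L1}(ii), $\Pi_\lambda$ is the unique tempered equilibrium with mass $\lambda$.
\end{theorem}

Lemma \ref{L1} shows that (iii) implies (ii). Conversely, we may multiply $G(x,y,\xi)$ in \eqref{rev} by any function of $x+y+\m(\xi)$. So (ii) is inherited by almost every conditional law of $\mu$ given $\m$, and Lemma \ref{L2} yields (iii). Next, \eqref{dom} allows us to take $G(x,y,\xi)=f_\varphi(\xi\oplus(x+y))-f_\varphi(\xi\oplus x\oplus y)$ in \eqref{rev}, so (ii) implies (i).

The rest of this section proves that (i) implies (ii). We fix a tempered equilibrium $\mu$ and a large integer $n$. We write $a\lesssim b$ if $a\leq n^{o(1)}b$, uniformly in all other variables. A quantity is {\it negligible} if it is $O(n^{-A})$ for every $A$. Set
$$\ell=\lceil n^{(1-\beta)/16}\rceil,\qquad J=\ell^4,\qquad R=\lceil144/(1-\beta)\rceil,\qquad B=n^{(\alpha-1)^+}.$$

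\subsection{Sampling}
Given $\x$, let $Y_i$ be independent Poisson variables with means $nx_i$. Put
$$p_j(x)=\e^{-nx}(nx)^j/j!\,,\qquad A_k=\sum_ix_i\1_{\{Y_i=k\}}.$$
A {\it state} $v$ is a finite multiset of integers larger than $J$. We write $v_j$ for the multiplicity of $j$ in $v$, and $|v|=\sum jv_j$. The state $v\oplus j$ is obtained by adding $j$ to $v$, {\it with the convention that $v\oplus j=v$ if $j\leq J$}. Let $V$ be the state formed by those $Y_i$ which exceed $J$. Define $V^i$ and $V^{i,i'}$ similarly, omitting the indicated indices.

\begin{lemma}\label{L3}
There is a sequence $\omega=n^{o(1)}$, $\omega\geq1$, such that the event $\G$ defined by the following conditions has a complement of negligible probability:

{\rm (a)} $|Y_i-nx_i|\leq\frac14(Y_i\vee J)^{2/3}$ for all $i$;

{\rm (b)} $\max V\leq n\omega/2$ and $|V|\leq nB\omega/2$;

{\rm (c)} $|A_k-\int_0^1xp_k(x)\rho(x)\d x|\leq\omega Jn^{\beta-1}$ for $1\leq k\leq J$.
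\end{lemma}

\proof Let $T=\sum_i(1\wedge n^2x_i^2)$. By \eqref{temp}, $\|T\|_p\leq C_pn^{2\beta}$. Poisson tail bounds show that, given $\x$, (a) fails with probability at most $CT\exp(-J^{1/3}/C)$.

When (a) holds, we have $\max V\leq2nx_1$ and $|V|\leq2n\sum x_i\1_{\{x_i>1/n\}}$. The $L^p$ norm of the last sum is at most $C_pB\log n$.

For (c), let $\psi(x)=xp_k(x)$, so that $\psi'=(k+1)(p_k-p_{k+1})$. Then
$$\E(A_k\mid\x)-\int_0^1\psi\rho=\int_0^\infty\psi'(\eps)(N(\eps)-\bar\rho(\eps))\d\eps$$
has $L^p$ norm at most $C_pJn^{\beta-1}$. For integers $q\geq2$ we have $\sum_ix_i^qp_k(x_i)\leq(C_qJ/n)^qT$. Rosenthal's inequality, applied given $\x$, therefore yields the same bound for $\|A_k-\E(A_k\mid\x)\|_p$. We conclude by Markov's inequality, letting $p$ tend to infinity slowly with $n$. \QED

\subsection{Poisson weights}
Let $\rho_n=\rho\1_{]0,4\omega]}$ and
$$w_j=\int p_j\rho_n\quad(j\geq2),\qquad a_j=\int xp_j(x)\rho_n(x)\d x\quad(j\geq1).$$
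By (A2), $\log\rho(x)$ is an $n^{o(1)}$-Lipschitz function of $\log x$ on $]0,4\omega]$. In particular, for $k\leq J$ the contribution of $x>1$ to $a_k$ is negligible. By (A1),
\begin{equation}\label{ak}
C^{-1}n^{\alpha-1}k^{-\alpha}\leq a_k\leq Cn^{\alpha-1}k^{-\alpha}\qquad\hbox{for }1\leq k\leq J .
\end{equation}
For $j,k\geq1$, the splitting of a mass $z$ which carries $j+k$ sample points is described by
$$\Phi_{jk}(z)=\binom{j+k}j\int_0^1zF(sz,(1-s)z)\,s^j(1-s)^k\d s .$$
Call a function $\Phi$ {\it admissible} if it is the identity or one of the $\Phi_{jk}$. By (A2), admissible functions satisfy $|(x\partial_x)^r\Phi|\lesssim\Phi$ on $]0,4\omega]$, for each fixed $r$. For $j>J$, put
$$q_j=p_j/w_j,\qquad q_j^\Phi=p_j\Phi\Big/\!\int p_j\Phi\rho_n,\qquad I_j=\{x:|\log(nx/j)|\leq j^{-1/3}\}.$$
The next lemma expresses a tilt by $\Phi$ in terms of shifts of $j$ by multiples of $\ell$, with small coefficients.

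\begin{lemma}\label{L4}
Let $J<j\leq n\omega$ and let $\Phi$ be admissible. There are numbers $b_1,\ldots,b_R$ with $|b_s|\lesssim1/\ell$ such that, on $I_j$,
$$|q_j^\Phi-q_j|\lesssim\frac{q_j}\ell\qquad\hbox{and}\qquad\Big|q_j^\Phi-q_j-\sum_{s=1}^Rb_s(q_{j+s\ell}-q_j)\Big|\lesssim\frac{q_j}n .$$
Moreover $\int p_j\Phi\rho_n\sim w_j\Phi(j/n)$, $w_{j+s\ell}\sim w_j$ for $0\leq s\leq R$, and $|\log w_j|\lesssim1$, all uniformly.
\end{lemma}

\proof Write $\langle\cdot\rangle$ for the mean under the probability density $q_j\rho_n$, and set $t=\log(nx/j)$. On its range, which contains $]-\infty,1]$, the variable $t$ has a density proportional to
$$\exp\left(-j(\e^t-1-t)+O(n^{o(1)}|t|)\right).$$
For $|t|\geq j^{-1/3}$ we have $j(\e^t-1-t)\geq j^{2/3}|t|/3$. Hence the complement of $I_j$ contributes negligibly to $\langle\e^{R\ell|t|}\rangle$. It also follows that $w_j$ is within a factor $n^C$ of $\rho(j/n)$, whence $|\log w_j|\lesssim1$. Next, $\Phi(x)/\Phi(j/n)=\exp O(n^{o(1)}|t|)$, and $|t|\leq\ell^{-4/3}$ on $I_j$. This gives the first inequality and $\langle\Phi\rangle\sim\Phi(j/n)$.

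Normalize $\Phi$ so that $\langle\Phi\rangle=1$, and let $\tau=\e^{\ell t}$. On $I_j$ we have $|\tau-1|\leq2\ell^{-1/3}$, so $\langle\tau^s\rangle\sim1$ for $s\leq R$. Since $\partial_\tau=(\ell\tau)^{-1}x\partial_x$, the derivatives of $\Phi$ with respect to $\tau$ of orders $1,\ldots,R+1$ are all $\lesssim1/\ell$ on $I_j$. As $\ell^{R/3}\geq n^3$, Taylor's formula at $\tau=1$ gives
$$\Phi=\sum_{s=0}^Rb'_s\tau^s+O(n^{-2})\quad\hbox{on }I_j,\qquad\hbox{with }|b'_s|\lesssim1/\ell\hbox{ for }s\geq1 .$$
Take means and subtract, to get $\Phi-1=\sum_{s\geq1}b'_s(\tau^s-\langle\tau^s\rangle)+O(n^{-2})$ on $I_j$. Now $q_{j+s\ell}=q_j\tau^s/\langle\tau^s\rangle$, so the second inequality holds with $b_s=b'_s\langle\tau^s\rangle$. Finally
$$w_{j+s\ell}/w_j=\langle\tau^s\rangle j^{s\ell}j!/(j+s\ell)!\sim1,$$
because $\ell^2=o(j)$. \QED

In particular, for $J<j\leq n\omega$ we have $a_j\sim jw_j/n$, and $a_{j+s\ell}\sim a_j$ as long as $s\leq R$ and $j+s\ell\leq n\omega$. Further, for $J<j+k\leq n\omega$, the relation \eqref{F} gives
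\begin{equation}\label{db}
\int p_{j+k}\Phi_{jk}\rho_n=\iint_{x+y\leq4\omega}xp_j(x)\rho(x)\,yp_k(y)\rho(y)\,\d x\,\d y=(1+O(1/n))\,a_ja_k .
\end{equation}
Indeed $p_j,p_k\leq\e^{-n/4}$ on $[2\omega,4\omega]$, whereas $|\log a_j|$, $|\log a_k|$ and $|\log\rho|$ on that interval are $\lesssim1$. We also note that
\begin{equation}\label{sumPhi}
\sum_{j+k=l}\Phi_{jk}(z)\leq2\int_0^{z/2}F(y,z-y)\,(1\wedge ly/z)\,\d y .
\end{equation}
By (A3), this is always at most $Cl(1+z)^C$, and it is $\lesssim Bz$ when $z=l/n\leq\omega$. With \eqref{db} and Lemma \ref{L4}, we obtain
\begin{equation}\label{S2}
\sum_{j+k=l}a_ja_k\lesssim Ba_l\qquad\hbox{for }J<l\leq n\omega .
\end{equation}

\subsection{Fluxes}
An {\it edge} is a triple $e=(v,j,k)$, where $v$ is a state, $j,k\geq1$ and $j+k>J$. Its ends are
$$e^-=v\oplus j\oplus k\qquad\hbox{and}\qquad e^+=v\oplus(j+k).$$
The merging flux and the splitting flux through $e$ are
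$$M(e)=\E\sum_{i\neq i'}x_ix_{i'}\1_{\{Y_i=j,\,Y_{i'}=k,\,V^{i,i'}=v\}},\qquad S(e)=\E\sum_i\Phi_{jk}(x_i)\1_{\{Y_i=j+k,\,V^i=v\}}.$$
By \eqref{dom},
\begin{equation}\label{tot}
\sum_ejk\,(M(e)+S(e))\leq Cn^2 .
\end{equation}
We claim that for every bounded function $g$ on states,
\begin{equation}\label{bal}
\sum_e(M(e)-S(e))(g(e^-)-g(e^+))=0 .
\end{equation}
As the fluxes are summable, it suffices to consider $g(v)=\prod z_j^{v_j}$, where $z_j\in[0,1]$ and all but finitely many $z_j$ are equal to $1$. Then $\E(g(V)\mid\x)=f_\varphi(\x)$ with $\varphi=\sum_{j>J}(1-z_j)p_j$. Since $\varphi(0)=\varphi'(0)=0$, we can cut $\varphi$ off near $0$ and $\infty$ while keeping its first two derivatives bounded. By \eqref{dom} and dominated convergence, $\E\,\LL f_\varphi(\x)=0$. Poisson counts add when masses merge, and they divide binomially when a mass splits. So this last identity is exactly \eqref{bal}.

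Let $\V$ be the set of states with $\max v\leq n\omega$ and $|v|\leq nB\omega$. It has at most $2^{n^2}$ elements. Let $\V^\circ\subset\V$ be the set of states which satisfy the bounds of Lemma \ref{L3}(b). Let $\EE$ be the set of edges with both ends in $\V$; it contains every edge with an end in $\V^\circ$. We write $\EE_1$ for the set of edges of $\EE$ with $j,k>J$. Define
$$\gamma(v)=\prod_{j>J}\frac{w_j^{v_j}}{v_j!},\qquad c(e)=\gamma(v)a_ja_k,\qquad h(v)=\frac{\P(V=v)+\e^{-n^3}}{\gamma(v)},\qquad u=\sqrt h .$$
For $k>J$ and $v'=v\oplus k\in\V$, we have $\gamma(v)a_k\sim\gamma(v')\,kv'_k/n$. Also $\sum_{k\leq J}a_k\lesssim B$ by \eqref{ak}. Hence
\begin{equation}\label{S1}
\sum_{(v,k):\,v\oplus k=v'}\gamma(v)a_k\lesssim B\gamma(v')\qquad\hbox{for }v'\in\V .
\end{equation}
By \eqref{S2} and \eqref{S1}, the sum of $c(e)$ over the edges of $\EE$ with a given end $v'$ is $\lesssim B^2\gamma(v')$. Therefore
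\begin{equation}\label{S3}
\sum_{e\in\EE}c(e)h(e^\pm)\lesssim B^2,\qquad\hbox{and}\quad\sum_{e\in\EE,\ e^\pm\notin\V^\circ}c(e)h(e^\pm)\ \hbox{ is negligible.}
\end{equation}
The $L^p$ norms of $|V|$ and of $\sum x_iY_i$ grow at most polynomially in $n$. By \eqref{sumPhi} and the Cauchy-Schwarz inequality, the total contribution of $\G^c$ to all the fluxes is thus negligible. In particular the total flux through the edges outside $\EE$ is negligible.

We now compare $M(e)$ with $c(e)h(e^-)$, and $S(e)$ with $c(e)h(e^+)$. The {\it shifts} of $e^+$ are the states $v\oplus(j+k+s\ell)$ with $0\leq s\leq R$. The shifts of $e^-$ are the states $v\oplus(j+s\ell)\oplus(k+s'\ell)$ with $0\leq s,s'\leq R$, where we require $s=0$ if $j\leq J$, and $s'=0$ if $k\leq J$. The shifts of an end which lies in $\V^\circ$ belong to $\V$. Set
$$\Delta^\pm(e)=\1_{\{e^\pm\in\V^\circ\}}\sum_{v'\ {\rm shift\ of}\ e^\pm}|u(v')-u(e^\pm)|,\qquad\eta=J^3n^{\beta-\alpha}.$$
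When $\alpha\geq1$, we have $1/n\leq\eta\leq1/\ell$.

\begin{lemma}\label{L5}
Suppose that $\alpha\geq1$. For $e\in\EE$ we can write
$$M(e)=c(e)(h(e^-)+\zeta^-(e))+r^-(e),\qquad S(e)=c(e)(h(e^+)+\zeta^+(e))+r^+(e),$$
where $\sum_e|r^\pm(e)|$ is negligible and
\begin{align}
|\zeta^\pm(e)|&\lesssim h(e^\pm)/\ell,\label{crude}\\
|\zeta^\pm(e)|&\lesssim\eta\,h(e^\pm)+\ell^{-1}u(e^\pm)\Delta^\pm(e).\label{fine}
\end{align}
For $\alpha<1$, such decompositions hold with the bound \eqref{crude}, for $S$ on $\EE$ and for $M$ on $\EE_1$.
\end{lemma}

\proof We neglect quantities whose absolute values have a negligible sum over $\EE$, since they can be put into $r^\pm$. If $e^\pm\notin\V^\circ$, we take $\zeta^\pm(e)=0$, by \eqref{S3} and the remark which follows it. So we assume that the relevant end lies in $\V^\circ$.

Let ${\mathcal C}_v=\E\sum_i\1_{\{V^i=v\}}\delta_{x_i}$. For $l>J$ we have $\int p_l\,\d{\mathcal C}_v=(v_l+1)\P(V=v\oplus l)$, that is
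\begin{equation}\label{camp}
\int q_l\,\d{\mathcal C}_v=\gamma(v)\,\frac{\P(V=v\oplus l)}{\gamma(v\oplus l)}\,.
\end{equation}
With $l=j+k$, the identity \eqref{db} gives
$$S(e)=(1+O(1/n))\,a_ja_k\int q_l^{\Phi_{jk}}\,\d{\mathcal C}_v .$$
On $\G$, the equality $Y_i=l+s\ell$ with $0\leq s\leq R$ forces $x_i\in I_l$, by Lemma \ref{L3}(a). The ratios $a_ja_k/w_{l+s\ell}$ are polynomially bounded by \eqref{S2}, and there are polynomially many pairs $(j,k)$. So both in $S(e)$ and in $a_ja_k\int q_{l+s\ell}\,\d{\mathcal C}_v$, we may neglect the integral over the complement of $I_l$. We may also neglect the term $\e^{-n^3}$ in $h$. Integrating the two inequalities of Lemma \ref{L4} and using \eqref{camp}, we find that $|S(e)/c(e)-h(e^+)|$ is at most $n^{o(1)}$ times each of
\begin{equation}\label{two}
h(e^+)/\ell\qquad\hbox{and}\qquad h(e^+)/n+\ell^{-1}\sum_{v'\ {\rm shift\ of}\ e^+}|h(v')-h(e^+)| .
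\end{equation}
This proves \eqref{crude}. If every shift satisfies $u(v')\leq2u(e^+)$, then
$$|h(v')-h(e^+)|\leq3u(e^+)|u(v')-u(e^+)|,$$
and \eqref{fine} follows. Otherwise $\Delta^+(e)\geq u(e^+)$, and \eqref{fine} follows from \eqref{crude}.

For $M$ there are three cases. If $j,k>J$, use the measure ${\mathcal C}^2_v=\E\sum_{i\neq i'}\1_{\{V^{i,i'}=v\}}\delta_{(x_i,x_{i'})}$. With $\Phi$ the identity,
$$M(e)=a_ja_k\int q_j^\Phi\otimes q_k^\Phi\,\d{\mathcal C}_v^2,\qquad\int q_j\otimes q_k\,\d{\mathcal C}_v^2=\gamma(v)\frac{\P(V=v\oplus j\oplus k)}{\gamma(v\oplus j\oplus k)}\,.$$
By Lemma \ref{L4}, on $I_j\times I_k$ the function $q_j^\Phi\otimes q_k^\Phi$ is a linear combination of the $q_{j+s\ell}\otimes q_{k+s'\ell}$, up to an error $\lesssim n^{-1}q_j\otimes q_k$. The coefficients sum to $1$, and they are $\lesssim1/\ell$ unless $s=s'=0$. We obtain \eqref{two} for $M$ and $e^-$, and conclude as before.

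In the remaining two cases $\alpha\geq1$. By Lemma \ref{L3}(c) and \eqref{ak}, on $\G$ we have $|A_k/a_k-1|\lesssim\eta$ for all $k\leq J$. If $k\leq J<j$, or symmetrically, then up to a neglected term,
$$M(e)=\E\Big(A_k\sum_ix_i\1_{\{Y_i=j,\,V^i=v\}}\Big)=(1+O(n^{o(1)}\eta))\,a_ja_k\int q_j^\Phi\,\d{\mathcal C}_v ,$$
and we argue as for $S$. If $j,k\leq J$, then
$$M(e)=\E\Big(A_jA_k-\1_{\{j=k\}}\sum_ix_i^2\1_{\{Y_i=j\}}\,;\,V=v\Big).$$
On $\G$, the last sum is at most $2JA_j/n\lesssim\eta a_j^2$. So the relative error is $\lesssim\eta$. \QED

\subsection{Entropy production}
Apply \eqref{bal} with $g=\1_\V\log h$. Since $|\log\gamma|\lesssim n^2$ on $\V$, we have $|g|\leq2n^3$. Thus
\begin{equation}\label{ent}
\sum_{e\in\EE}(M(e)-S(e))\log\frac{h(e^-)}{h(e^+)}\quad\hbox{is negligible,}
\end{equation}
and this remains true when we drop the terms $r^\pm$ or contributions of $\G^c$.

We shall use the following inequality, valid for $a,b>0$ and $|\zeta|\leq(a\vee b)/4$:
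\begin{equation}\label{elem}
(a-b+\zeta)\log(a/b)\geq(\sqrt a-\sqrt b)^2-8\zeta^2/(a\vee b).
\end{equation}
To check it, suppose that $a\geq b$. If $|\zeta|\leq(a-b)/2$, use $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$. Otherwise $b\geq a/2$, so that $\log(a/b)\leq4|\zeta|/a$ and $(\sqrt a-\sqrt b)^2\leq4\zeta^2/a$.

\begin{lemma}\label{L6}
As $n\to\infty$, the quantity $D_1=\sum_{e\in\EE_1}c(e)(u(e^-)-u(e^+))^2$ tends to $0$.
\end{lemma}

\proof {\it The case $\alpha\geq1$.} Let $D\geq D_1$ be the same sum taken over all of $\EE$. By \eqref{crude}, we can apply \eqref{elem} to each term of \eqref{ent}, with $\zeta=\zeta^--\zeta^+$. Then \eqref{fine} and \eqref{S3} give
\begin{equation}\label{key}
D\lesssim\eta^2B^2+\ell^{-2}\sum_{e\in\EE}c(e)\left(\Delta^-(e)^2+\Delta^+(e)^2\right).
\end{equation}
The point is that a shift is itself a transition of the sample. Namely, for $j>J$ and $1\leq s\leq R$ we have $s\ell\leq J$, so the edge $(v,j,s\ell)$ joins $v\oplus j$ to $v\oplus(j+s\ell)$. Let
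$$\delta_s(v,j)=\left(u(v\oplus(j+s\ell))-u(v\oplus j)\right)^2,\qquad H=\sum\gamma(v)a_j\,\delta_s(v,j),$$
where the sum runs over all the edges of this form in $\EE$. By \eqref{ak} we have $a_{s\ell}\geq C^{-1}B\ell^{-\alpha}$, and therefore
\begin{equation}\label{HD}
H\leq CB^{-1}\ell^\alpha D .
\end{equation}
By \eqref{S2}, $\sum c(e)\Delta^+(e)^2\lesssim BH$. For a shift $v'=v\oplus(j+s\ell)\oplus k'$ of $e^-$, with $k'=k+s'\ell$, we have
$$(u(v')-u(e^-))^2\leq2\delta_s(v\oplus k',j)+2\delta_{s'}(v\oplus j,k),$$
where $\delta_0=0$. Multiply by $c(e)=\gamma(v)a_ja_k$. In the first term, use $a_k\sim a_{k'}$ and sum over $(v,k')$ with $v\oplus k'$ fixed. In the second, sum over $(v,j)$ with $v\oplus j$ fixed. By \eqref{S1}, this gives $\sum c(e)\Delta^-(e)^2\lesssim BH$. Combining these bounds with \eqref{key} and \eqref{HD}, we arrive at
$$D\lesssim\eta^2B^2+\ell^{\alpha-2}D .$$
Now $D$ is finite, $\alpha<2$, and $\ell$ grows like a power of $n$. Hence
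$$D\lesssim\eta^2B^2=J^6n^{2\beta-2}\leq Cn^{-(1-\beta)/2}.$$

{\it The case $\alpha<1$.} Here $B=1$. By \eqref{elem}, \eqref{crude} and \eqref{S3}, the edges of $\EE_1$ contribute at least $D_1-o(1)$ to \eqref{ent}. It remains to show that those of $\EE_0=\EE\setminus\EE_1$ contribute at least $-o(1)$.

For $e\in\EE_0$, let $M'$ be the contribution of $\G$ to $M(e)$, and let $S'=S(e)-r^+(e)$. Write $c=c(e)$ and $h^\pm=h(e^\pm)$, so that $ch^+/2\leq S'\leq2ch^+$. On $\G$ we have $\sum_{k\leq J}A_k\lesssim J^2n^{\beta-1}$ and $\sum_{j>J}A_j\leq2|V|/n\lesssim1$. With \eqref{ak} and \eqref{S1}, this yields
$$\sum_{\EE_0}M'\lesssim J^2n^{\beta-1}\qquad\hbox{and}\qquad\sum_{\EE_0}ch^-\lesssim Jn^{\alpha-1}.$$
Both bounds are negative powers of $n$. Also $M'\lesssim\P(V=e^-)$ and $c\geq C^{-1}n^{-2}\gamma(e^-)$, so that $M'\leq n^3ch^-$.

If $h^-\geq h^+$, then $(M'-S')\log(h^-/h^+)\geq-2ch^-$. If $h^-<h^+$, this product is nonnegative unless $M'>S'$. In that event $h^+/h^-\leq2n^3$, and the product is at least $-M'\log(2n^3)$. Summing over $\EE_0$ completes the proof. \QED

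\noindent{\bf End of the proof of Theorem \ref{T1}:}\hskip10pt Fix $\eps>0$, and write $\sum'$ for a sum over the edges of $\EE$ with $j,k\geq\eps n$. For large $n$ these edges lie in $\EE_1$. By \eqref{tot} and \eqref{crude}, the sums $\sum'c(e)h(e^\pm)$ remain bounded as $n\to\infty$. Lemma \ref{L5} and the Cauchy-Schwarz inequality then give
$${\sum}'|M(e)-S(e)|\leq{\sum}'c(e)|h(e^-)-h(e^+)|+o(1)\leq C_\eps\sqrt{D_1}+o(1),$$
which tends to $0$. The flux outside $\EE$ is negligible. So for $G(x,y,\xi)=\chi(x,y)f_\varphi(\xi)$, where $\chi$ is continuous with compact support in $]0,\infty[^2$ and $f_\varphi$ is a test function,
$$\sum_e(M(e)-S(e))\,G(j/n,k/n,v/n)\longrightarrow0 .$$
The sums involving $M$ and $S$ converge respectively to the left-hand side and to the right-hand side of \eqref{rev}. This follows from the law of large numbers for Poisson variables and dominated convergence. For the domination, use \eqref{dom} and the bounds $|\chi(x,y)|\leq Cxy$ and $\E(\varphi(Y_i/n)\mid\x)\leq Cx_i^2$. Such functions $G$ determine the two measures in \eqref{rev}, so $\mu$ is reversible. \QED

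It may help to see where the two restrictions on the exponents come from. The masses of order $1/n$ act as a reservoir, which exchanges particles with the sample at a total rate of about $n^{2\alpha-2}$. Its density is off equilibrium by a relative amount $n^{\beta-\alpha}$, and the entropy it injects is quadratic in this amount. This gives $n^{2\beta-2}$, whence $\beta<1$. The other error is due to our ignorance of the exact masses behind the sample. It has the size of a second order Dirichlet form, whereas merging with small masses dissipates entropy like a non-local form. Comparing the two on increments of length $\ell$ produces the factor $\ell^{\alpha-2}$.

\section{Some consequences}
\subsection{Partitions of the unit mass}
Let $\alpha<1$, and let $\PM$ be the set of configurations with sum $1$, endowed with the topology of coordinatewise convergence. By (A3) the total jump rate is bounded on $\PM$, so $\LL$ generates a step Markov process ${\bf X}$ on $\PM$. Since test functions determine finite measures, its invariant laws are exactly the equilibria carried by $\PM$. No temperedness assumption is needed here.

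\begin{theorem}\label{T2}
Let $\alpha<1$ and assume {\rm (A1)--(A3)}. The Poisson-Kingman law $\Pi_1$ is the unique invariant law of ${\bf X}$. For every initial state in $\PM$, the law of ${\bf X}(t)$ converges weakly to $\Pi_1$ as $t\to\infty$.
\end{theorem}

\proof For $\eps\leq1$, let $s=s_\eps=\sum x_i\1_{\{x_i\leq\eps\}}$ and $m=m_\eps=s_\eps-s_{\eps/2}$. Splittings which increase $s$ occur at rate at most $C\eps^{1-\alpha}$, and they increase it by at most $2\eps$. Mergings never increase $s$. Those involving two terms in $]\eps/2,\eps]$ decrease it by at least $\eps$, and they occur at rate at least $\frac12(m^2-\eps m)\geq\frac14(m^2-\eps^2)$. When $m\geq\eps$ we have $s^{p+1}-(s-\eps)^{p+1}\geq\eps m^p$. Hence, for every integer $p\geq0$,
\begin{equation}\label{lyap}
\LL(s^{p+1})\leq C_p\,\eps^{2-\alpha}(s+2\eps)^p-\tfrac14\eps\,m^{p+2}.
\end{equation}
Put $b=(1-\alpha)/2$. Under an invariant law, \eqref{lyap} gives $\E\,m_\eps^{p+2}\leq C_p\eps^{2b}\,\E(s_\eps+2\eps)^p$. Since $s_\eps=\sum_{k\geq0}m_{2^{-k}\eps}$, an induction on even $p$ shows that $\|s_\eps\|_p\leq C_p\eps^b$. Summing over dyadic scales, we get $\|N(\eps)\|_p\leq C_p\eps^{b-1}$. So every invariant law is tempered, with $\beta=1-b$, and the first assertion follows from Theorem \ref{T1}.

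Now start from $\x\in\PM$. Let $\eps_k=2^{-k}$ and $y_k(t)=\E\,s_{\eps_k}({\bf X}(t))$. By \eqref{lyap} with $p=0$ and Jensen's inequality,
$$y_k'\leq C\eps_k^{2-\alpha}-\tfrac14\eps_k(y_k-y_{k+1})^2 .$$
Given $\delta>0$, choose $A$ so large that $y_k(0)<\delta+A\eps_k^b$ for all $k$, and $A^2(1-2^{-b})^2>4C$. We claim that these bounds on the $y_k$ hold at all times. On a bounded time interval they hold for all large $k$, because $y_k(t)\leq y_k(0)+Ct\eps_k^{2-\alpha}$. If one of the others failed for a first time, we would have $y_k-y_{k+1}\geq A(1-2^{-b})\eps_k^b$ at that time. This gives $y_k'<0$, which is absurd.

Consider the laws $\mu_t$ of ${\bf X}(t)$ on the compact space of configurations with sum at most $1$. The preceding bound shows that their limit points as $t\to\infty$ are carried by $\PM$. The function $\LL f_\varphi$ is continuous on this compact space, by \eqref{dom} and $x_i\leq1/i$. Moreover $\mu_t(\LL f_\varphi)\to0$. Indeed $\LL=q(P-{\rm Id})$ for some constant $q$ and some Markov kernel $P$, and a Poisson law with a large mean is close in total variation to its translate by $1$. So every limit point is an equilibrium on $\PM$, and is thus equal to $\Pi_1$. \QED

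The gamma case gives ${\rm PD}(0,\theta)$, for any $\theta>0$. The stable case sheds some light on \cite{Be}. Let $0<\alpha<1$ and $\rho(x)=cx^{-1-\alpha}$. By scaling, $\Pi_1$ is the law ${\rm PD}(\alpha,0)$ conditioned on $L=c/\alpha$, where $L=\lim_{i\to\infty}ix_i^\alpha$. The law ${\rm PD}(\alpha,\theta)$ has a density proportional to $L^{\theta/\alpha}$ with respect to ${\rm PD}(\alpha,0)$; see \cite{PK}. So it is reversible for the split-and-merge process in which the constant $c$ is taken to be $\alpha L(\x)$. However, $L$ is unchanged by finitely many binary splittings or mergings. No step process with such transitions can therefore have ${\rm PD}(\alpha,\theta)$ as its only invariant law, in contrast with the process of \cite{Be}.

\subsection{Infinite total mass}
Let ${\mathcal A}_\lambda$ be Aldous' limit law \cite{Al} for the ranked component sizes of the random graph $G(n,n^{-1}+\lambda n^{-4/3})$, rescaled by $n^{-2/3}$. For $\rho$ given by \eqref{ER}, the limit
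$$\kappa=\lim_{\eps\to0}\Big((2/\pi)^{1/2}\eps^{-1/2}-\int_\eps^1x\rho(x)\d x\Big)$$
is finite.

\begin{corollary}\label{C1}
Let $\rho$ be given by \eqref{ER}. For every $\lambda\in\R$, the law ${\mathcal A}_\lambda$ is the unique tempered equilibrium with mass $\lambda+\kappa$.
\end{corollary}

\proof We use three results of Janson and Spencer \cite{JS}. First, the intensity of ${\mathcal A}_\lambda$ is $\rho(x)\exp(((\lambda-x)^3-\lambda^3)/6)$ (their Theorem 4.1). Second, under its Palm distribution at $x$, the other terms have the law ${\mathcal A}_{\lambda-x}$ (their Theorem 8.1). Hence \eqref{loc} holds, and both sides of \eqref{rev} are equal to
$$\iint xy\rho(x)\rho(y)\,\e^{((\lambda-x-y)^3-\lambda^3)/6}\,{\mathcal A}_{\lambda-x-y}(G(x,y,\cdot))\,\d x\,\d y .$$
Third, the sum of the terms larger than $\eps$ has mean $(2/\pi)^{1/2}\eps^{-1/2}+\lambda+O(\eps^{1/2})$ and variance $O(\eps^{1/2})$ (their Theorem 1.1). So $\m=\lambda+\kappa$ a.s. Lemma \ref{L2} gives ${\mathcal A}_\lambda=\Pi_{\lambda+\kappa}$, and Theorem \ref{T1} applies. \QED

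If the factor $\Psi$ is removed from \eqref{ER}, Theorem \ref{T1} characterizes in the same way the jumps of the $3/2$-stable bridges. These are the limiting tree sizes in critical random forests; see Section 7.4 of \cite{CC}. We finally check that each of these equilibria is that of an ergodic Markov semigroup.

\begin{corollary}\label{C2}
In each of the cases of Lemma \ref{L1}(ii), the Friedrichs extension of $\LL$ generates a symmetric Markov semigroup $(P_t)$ on $L^2(\Pi_\lambda)$, and $P_tf\to\Pi_\lambda(f)$ in $L^2(\Pi_\lambda)$ for every $f$.
\end{corollary}

\proof On the algebra spanned by the test functions, $\LL$ takes values in $L^2(\Pi_\lambda)$. By \eqref{rev} it is symmetric, and
$$-\Pi_\lambda(f\LL f)=\frac12\,\Pi_\lambda\Big(\sum_{i\neq i'}x_ix_{i'}\big(f(\x^{i,i'}\oplus(x_i+x_{i'}))-f(\x)\big)^2\Big).$$
This form is thus closable. It does not increase when $f$ is composed with a polynomial which is $1$-Lipschitz on an interval containing the range of $f$. So its closure is a Dirichlet form, which vanishes on constants. If $f$ is a bounded invariant probability density for the associated semigroup, then $f\Pi_\lambda$ is a tempered equilibrium with mass $\lambda$, and $f=1$ by Theorem \ref{T1}. By truncation, all invariant functions are constant, and the convergence follows from the spectral theorem. \QED

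Two questions are left open when $\alpha\geq1$. The null sequence is an equilibrium which is not tempered, so some assumption is needed in Theorem \ref{T1}; we do not know whether every equilibrium is a mixture of this one and of the bridge laws. Nor have we proved the analogue of the convergence in Theorem \ref{T2} from a prescribed initial configuration.

\end{document}
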